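\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dper}{d^{\rm per}}
\newcommand{\dstr}{d^{\rm str}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\title{Shock fluctuations for TASEP\\ on a ring with a slow bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the stationary totally asymmetric simple exclusion process with $n$ particles on a ring of $L$ sites, one bond having rate $r<1$. Janowsky and Lebowitz predicted in 1992 that the shock created by this bond fluctuates on the scale $L^{1/2}$, except at half filling, where the scale is $L^{1/3}$. We prove this for every $r\in(0,1)$. The variance of the shock position is of order $|L-2n|+L^{2/3}$, and we obtain the limit process in time in all regimes, with convergence of moments. At half filling it is the difference of two KPZ fixed points with independent noises and the same Brownian initial profile.
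\end{abstract}

\section{Introduction}
The totally asymmetric simple exclusion process (TASEP) is a basic model of one-dimensional transport in the Kardar-Parisi-Zhang (KPZ) class. Particles jump to the right at rate one, provided that the target site is empty. Janowsky and Lebowitz~\cite{JL92} placed it on a ring of $L$ sites and lowered the rate of a single bond to $r<1$. For densities in an interval around $1/2$, the stationary state then separates into a dense phase behind the slow bond and a dilute phase in front of it. The two phases meet again at a shock, far away from the defect.

From simulations and heuristic arguments, Janowsky and Lebowitz predicted that the shock position has standard deviation of order $L^{1/2}$ if the density differs from $1/2$, and of order $L^{1/3}$ at half filling. Their explanation is that the slow bond sends identical noise to both sides. At half filling the two signals reach the shock simultaneously and cancel, so that only the randomness of the bulk remains. No formula for the stationary measure is known for general $L$, and to our knowledge neither exponent has been proven for any $r\in(0,1)$. A variant with deterministic bulk dynamics was solved by Sch\"utz~\cite{Sch93}, but it lacks the noise responsible for the exponent $1/3$.

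Rigorous work on the slow bond has mostly concerned the current and the infinite line. Bounds and expansions for the current are in~\cite{JL94,CLST13}, and the hydrodynamic limit is in~\cite{Se01}. Basu, Sidoravicius and Sly~\cite{BSS14} proved that every $r<1$ lowers the maximal current; see~\cite{SSZ24} for the behavior as $r\to1$. Pinning to the defect, Gaussian fluctuations along it and invariant measures on $\Z$ are studied in~\cite{BSS14,BSaS17}. Shocks are well understood for the homogeneous TASEP on $\Z$. They are diffusive for product initial measures~\cite{FF94}, while for deterministic data they fluctuate as $t^{1/3}$ and the two sides contribute independent random variables~\cite{FN15,FGN19}. For the scaling limit on the homogeneous ring, see~\cite{ACS26}.

In this paper we prove the prediction of~\cite{JL92} for all $r\in(0,1)$ and all densities inside the coexistence interval. As in~\cite{JL92}, the shock is marked by a second class particle. If the number of particles is $L/2+\Or(L^{2/3})$, the fluctuations are of order $L^{1/3}$ and we identify their non-Gaussian limit, see Theorem~\ref{ThmKPZ}. The cancellation turns out to be incomplete. The noise of the slow bond survives as a Brownian motion shared by two variational problems, so the two sides of the shock are not independent. Further from half filling the limit is Gaussian, see Theorem~\ref{ThmGauss}. Theorem~\ref{ThmLocal} shows that the second class particle does separate the two phases, and gives the stationary profile across the shock.

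Our starting point is the method of Ferrari and Occelli~\cite{FO19} for the time-time covariance with generic initial profile. They enclose the increments of a profile for which no formula is available between those of two stationary systems with slightly different densities. This comparison, due to Cator and Pimentel~\cite{CP15,Pi18}, is valid on an event determined by exit points, whose probability they control well enough to obtain moments. Here the role of the generic profile is played by the history of the current through the slow bond. The comparison gives the slopes on the two sides of the shock, which turns a height difference into a position, as in~\cite{FGN19}. It also separates the randomness of the defect from that of the bulk. We combine it with the functional slow decorrelation argument of~\cite{CLW16}. Related uses of geodesics can be found in~\cite{BuF22,BF22}.

\bigskip
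\emph{Outline:} Section~\ref{sectModel} contains the model and the results. The comparison lemmas are proven in Section~\ref{sectStat}, and Section~\ref{sectBond} treats the slow bond on the line. In Section~\ref{sectRing} we reduce the shock position to two variational problems, whose limit is taken in Section~\ref{sectConv}. Theorem~\ref{ThmLocal} is proven in Section~\ref{sectLocal}. The appendix states the known asymptotics for step initial condition that we use.

\section{Model and results}\label{sectModel}

\subsection{TASEP with a slow bond}
Fix $r\in(0,1)$. Bond $x$ joins the sites $x$ and $x+1$. Consider first TASEP on $\Z$, with rate $r$ on bond $0$ and rate one elsewhere, in which initially the sites $x\leq0$ are occupied and the others are empty. Let $N_t$ be the number of jumps across bond $0$ up to time $t$. By subadditivity, $N_t/t$ converges almost surely and in $L^1$ to a constant $J\geq r/4$. The theorem of Basu, Sidoravicius and Sly~\cite{BSS14} states that $J<1/4$. We set
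\begin{equation}\label{eqConst}
v=\sqrt{1-4J},\qquad \rho_\pm=\frac{1\pm v}{2},\qquad \sigma^2=\lim_{t\to\infty}\frac{\Var(N_t)}{vJt}.
\end{equation}
The last limit exists and lies in $(0,\infty)$, see Proposition~\ref{propY}.

Now take the ring with sites $1,\ldots,L$, the slow bond joining $L$ and $1$. Run two configurations $\eta_t\leq\eta'_t$, with $n$ and $n+1$ particles, using the same Poisson clocks. They differ at one site $Q(t)\in\{1,\ldots,L\}$, the position of the \emph{second class particle}. We take $(\eta_t,Q(t))_{t\in\R}$ to be stationary and write $\eta=\eta_0$, $Q=Q(0)$. Throughout the paper
\begin{equation}
L\to\infty,\qquad n/L\to\rho\in(\rho_-,\rho_+).
\end{equation}
Conservation of mass places a shock between the densities $\rho_-$ and $\rho_+$ at
\begin{equation}
x_0=\Big\lfloor\frac L2+\frac{\Delta}{2v}\Big\rfloor,\qquad\textrm{where }\Delta=L-2n.
\end{equation}

\subsubsection*{The limit process}
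Let $\cS_1,\cS_2$ be Airy sheets~\cite{DOV22}, with the convention that $y\mapsto\cS_i(y,\theta)+(y-\theta)^2$ is an Airy$_2$ process. Let $B$ be a standard two-sided Brownian motion, the three being independent. For $w,\theta\in\R$ define
\begin{equation}\label{eqX}
X_w(\theta)=\max_{y\in\R}\{\sqrt2\sigma B(y)+\cS_1(y+w,\theta)\}-\max_{y\in\R}\{\sqrt2\sigma B(y)+\cS_2(y-w,\theta)\}.
\end{equation}
Each maximum is a KPZ fixed point at time one with a Brownian initial profile, the family considered in~\cite{CFS18,FO19}.

\subsection{Main results}
\subsubsection*{Fluctuations near half filling}
The travel time from the slow bond to the opposite point of the ring, and the associated scales of height and time, are
\begin{equation}
T=\frac{L}{2v},\qquad \alpha=2J^{2/3}T^{1/3},\qquad \beta=\frac{2J^{1/3}T^{2/3}}{v}.
\end{equation}
\begin{thm}\label{ThmKPZ}
Assume that $\Delta/(2v^2\beta)\to w\in\R$. Then
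\begin{equation}
\frac{2v}{\alpha}\big(Q(\beta\theta)-x_0\big)\longrightarrow X_w(\theta),\qquad\theta\in\R,
\end{equation}
in the sense of finite-dimensional distributions and of all joint moments. The law of $X_w(0)$ has no atoms and is not Gaussian.
\end{thm}

\subsubsection*{Fluctuations away from half filling}
\begin{thm}\label{ThmGauss}
Assume that $|\Delta|/L^{2/3}\to\infty$. Then, in the same sense,
\begin{equation}
\frac{Q(\theta|\Delta|/v^2)-x_0}{\sigma\sqrt{J|\Delta|/v^3}}\longrightarrow B(\theta+1)-B(\theta),\qquad\theta\in\R.
\end{equation}
\end{thm}

The two theorems contain the prediction of Janowsky and Lebowitz.
\begin{cor}\label{CorJL}
The ratio $\Var(Q)/(|L-2n|+L^{2/3})$ stays bounded away from $0$ and $\infty$. Moreover,
\begin{equation}
\Var(Q)\sim\begin{cases}
\sigma^2Jv^{-3}\,|1-2\rho|\,L,&\textrm{if }\rho\neq1/2,\\[2pt]
2^{-2/3}J^{4/3}v^{-8/3}\Var(X_0(0))\,L^{2/3},&\textrm{if }n=\lfloor L/2\rfloor.
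\end{cases}
\end{equation}
\end{cor}

\subsubsection*{The stationary state around the shock}
Let $\nu_\pm$ be the Bernoulli product measures with densities $\rho_\pm$, and let $\tau_z$ be the shift by $z$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\Or(L^{-k})$ for every $k$.
\begin{thm}\label{ThmLocal}
Let $\e\in(0,1/2)$.\\
(a) W.o.p., every interval of at least $L^\e$ sites in $[\e L,(1-\e)L]$ has density within $\e$ of $\rho_-$ if it lies to the left of $Q$, and within $\e$ of $\rho_+$ if it lies to the right of $Q$.\\
(b) For every local function $f$, uniformly in $z\in[\e L,(1-\e)L]$,
\begin{equation}
\E f(\tau_z\eta)=\Pb(Q>z)\,\nu_-(f)+\Pb(Q\leq z)\,\nu_+(f)+o(1).
\end{equation}
\end{thm}

\section{Comparison with the stationary TASEP}\label{sectStat}

\subsection{Height functions and paths}
An \emph{environment} consists of the rings of the Poisson clocks, drawn as marks on the columns $\{x\}\times\R$, one column for each bond. The height function satisfies $h(x,t)-h(x-1,t)=1-2\eta_t(x)$. At a mark on column $x$, the value $h(x)$ is replaced by $\min\{h(x-1),h(x+1)\}+1$.

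A \emph{path} is a curve made of finitely many horizontal unit steps, in either direction, and of upward segments of columns that contain no mark.\footnote{Horizontal steps can always be moved off the times of the marks, and at those times we define $d$ by right-continuity. This convention plays no role below.} Its cost is the number of horizontal steps. Let $d(y,s;x,t)$ be the minimal cost of a path from $(y,s)$ to $(x,t)$, and call the minimizers \emph{geodesics}. They need not be unique. The function $d$ satisfies the triangle inequality, is $1$-Lipschitz in $x$ and $y$, is at least $|x-y|$, and does not decrease when $[s,t]$ is enlarged. In the variables $(x,t)$ it obeys the update rule above. This gives the variational formula~\cite{Se98,DV21}
\begin{equation}\label{eqVar}
h(x,t)=\min_{y\in\Z}\{h(y,s)+d(y,s;x,t)\}.
\end{equation}
In particular $d(0,0;\cdot,t)$ is the height function with step initial condition.

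A path that realizes \eqref{eqVar}, with $s$ the initial time, is an \emph{$h$-geodesic}. If $p$ precedes $q$ on it, then the part between them costs $d(p;q)=h(q)-h(p)$. We will also use that two paths whose left-right order differs at two times have a common point.

Fix $\delta\in(0,1/100]$, and fix $\e>0$ so small that $|\Delta|+2\leq(v-\e)L$ and $x_0\in[\e L,(1-\e)L]$ for large $L$. Set
\begin{equation}
\ell=L^\delta,\quad m=\lfloor\ell^3\rfloor,\quad \kappa=L^{-1/5},\quad t_*=\lceil5L/v^2\rceil,\quad I=[-3t_*,0].
\end{equation}
The constants $C,c>0$ do not depend on $L$, which is always taken large.

\emph{In the rest of this section all bonds of $\Z$ have rate one.} The limit shape of $d$ is, for $|k|\leq u$ and any $\mu$,
\begin{equation}\label{eqg}
g(k,u)=\frac{u^2+k^2}{2u}=\frac{1-\mu^2}{2}u+\mu k+\frac{(k-\mu u)^2}{2u}.
\end{equation}
Note that $(1-v^2)/2=2J$. Let $a=(3+v)/4$ and $v_1=(1+3v)/4$, so that $v<v_1<(1+v_1)/2<a<1$.

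\begin{lem}\label{lemShape}
W.o.p., for all $s\leq t$ in $I$, $|x|,|y|\leq L^2$ and $|\mu|\leq v_1$, with $u=t-s$ and $k=x-y$,
\begin{align}
d(y,s;x,t)&\geq\frac{1-\mu^2}{2}u+\mu k+c\,\frac{(k-\mu u)^2}{1+|k|+u}-\ell(1+u)^{1/3},\label{eqLow}\\
d(y,s;x,t)&\leq g(k,u)+\ell(1+u)^{1/3}\qquad\textrm{if }u>0\textrm{ and }|k|\leq au.\label{eqUp}
\end{align}
\end{lem}
\begin{proof}
Let $|k|\leq au$. For integer times, use \eqref{eqg}, Proposition~\ref{propTails} and a union bound. Real times follow by monotonicity in $s$ and $t$. For bounded $u$ it suffices that w.o.p.\ none of these columns has more than $\sqrt\ell$ marks in a unit time interval. If $|k|>au$, then $d\geq|k|$ and
\[
|k|-\mu k-\tfrac{1-\mu^2}{2}u\geq(1-|\mu|)\big(|k|-\tfrac{1+|\mu|}{2}u\big)\geq c(|k|+u),
\]
which gives \eqref{eqLow}.
\end{proof}

\subsection{Exit points and comparison lemmas}
Let $h^\mu$ be the height function started at time $-3t_*$ from the Bernoulli measure of density $(1-\mu)/2$, independently of the marks. This measure is invariant, so at every time $h^\mu$ is a random walk with drift $\mu$.

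\begin{lem}\label{lemExit}
Let $\mu=\mu_L\in[v/4,v_1]$. W.o.p.\ the following hold. For all $s\in I$ and $|x|,|y|\leq L^2$,
\begin{equation}\label{eqRW}
|h^\mu(x,s)-h^\mu(y,s)-\mu(x-y)|\leq\ell(1+|x-y|)^{1/2}.
\end{equation}
For all $t\in I$ and $|x|\leq L$, every point $(y,t-u)$ of every $h^\mu$-geodesic to $(x,t)$ satisfies
\begin{equation}\label{eqExit}
|y-x+\mu u|\leq C(\ell^2+\ell^{1/2}u^{3/4}),\qquad\textrm{and in particular}\quad y\leq x+m.
\end{equation}
\end{lem}
\begin{proof}
At integer times \eqref{eqRW} follows from Hoeffding's inequality. The bound on the number of marks in the previous proof extends it to real times.

Suppose that $|y|\leq L^2$, and put $A=|y-x+\mu u|$. The point $y$ minimizes $h^\mu(\cdot,t-u)+d(\cdot,t-u;x,t)$. Comparing it with $x-\lfloor\mu u\rfloor$ by means of \eqref{eqg}--\eqref{eqRW} gives
\[
\frac{A^2}{1+A+u}\leq C\ell(1+A+u)^{1/2}.
\]
This implies the first bound in \eqref{eqExit}. Hence the geodesic never reaches $|y|=L^2$, and the bound holds at all of its points. Finally, $C\ell^{1/2}u^{3/4}\leq\mu u+C'\ell^2$ and $\ell^2=o(m)$.
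\end{proof}

The first comparison lemma says that a tilted geodesic hardly overshoots its endpoints.
\begin{lem}\label{lemConf}
W.o.p., for all $0\leq y<x\leq L$ and $s,t\in I$ with $t-s\geq L^{9/10}$ and $x-y\geq v(t-s)/2$, every geodesic from $(y,s)$ to $(x,t)$ stays in $[y-m,x+m]$.
\end{lem}
\begin{proof}
Let $\gamma$ be such a geodesic, take $\mu=v/4$, and let $\pi$ be an $h^\mu$-geodesic to $(x,t)$. By \eqref{eqExit}, $\pi$ is to the right of $y$ at time $s$ and never to the right of $x+m$. If $\gamma$ had a point $q$ to the right of $x+m$, it would meet $\pi$ before $q$. Following $\pi$ up to the meeting point and $\gamma$ afterwards gives an $h^\mu$-geodesic through $q$, contradicting \eqref{eqExit}. The other bound follows by a half-turn around the center of $[0,L]\times I$, which preserves the law of the environment.
\end{proof}

A \emph{strip path} is a path in $[0,L]$ with no vertical segment on the columns $0$ and $L$. Let $\dstr\geq d$ be the minimal cost among strip paths. It is also $1$-Lipschitz in the space variables, and it only depends on the columns $1,\ldots,L-1$.
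\begin{lem}\label{lemComp}
W.o.p., for all $z\in[\e L,(1-\e)L]$, all $x<x'$ within $L^{3/4}$ of $z$, and all $u$ with $|vu-z|\leq2\ell L^{3/4}$,
\begin{equation}\label{eqComp}
\begin{aligned}
h^{v-\kappa}(x',0)-h^{v-\kappa}(x,0)&\leq\dstr(0,-u;x',0)-\dstr(0,-u;x,0)\\
&\leq h^{v+\kappa}(x',0)-h^{v+\kappa}(x,0).
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
We have $\kappa u\geq cL^{4/5}\gg\ell L^{3/4}$. Let $\pi$ be an $h^{v+\kappa}$-geodesic to $(x',0)$. By \eqref{eqExit} it is to the left of $0$ at time $-u$, and it never reaches $L$. Its part after the last visit to column $0$ is therefore a strip path. This part meets any optimal strip path $\gamma$ from $(0,-u)$ to $(x,0)$. Exchanging $\pi$ and $\gamma$ after a common point gives
\[
\dstr(0,-u;x',0)+h^{v+\kappa}(x,0)\leq\dstr(0,-u;x,0)+h^{v+\kappa}(x',0).
\]
For the lower bound, an $h^{v-\kappa}$-geodesic to $(x,0)$ stays in $(0,L)$ during $[-u,0]$, again by \eqref{eqExit}. So it meets an optimal strip path from $(0,-u)$ to $(x',0)$, and we make the same exchange.
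\end{proof}

\section{The current through the slow bond}\label{sectBond}
In this section the environment is on $\Z$, with rate $r$ on column $0$ and rate one elsewhere. Let $D(s,t)$ be the minimal cost from $(0,s)$ to $(0,t)$. Then $D(0,t)=2N_t$, and $D(s,t)$ is at most twice the number of marks on column $0$ in $(s,t]$. Pinning and a central limit theorem are known for the corresponding last passage model~\cite{BSS14,BSaS17}. We derive the versions that we need directly from $J<1/4$.

Call an interval $(s,t)$ \emph{free} if $D(s,t)$ is attained by a path with no vertical segment on column $0$. Each excursion from column $0$ of a geodesic spans a free interval. Let $\Lambda_u$ be the supremum of the lengths of the free intervals containing $u$. If there is none, we set $\Lambda_u=0$ and call $u$ a \emph{cut time}. In that case every geodesic from $(0,s)$ to $(0,t)$ with $s\leq u\leq t$ passes through $(0,u)$.

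\begin{lem}\label{lemPin}
For all $b,t\geq1$,
\begin{equation}
\Pb(\Lambda_0\geq b)\leq Ce^{-cb^{2/3}},\qquad\Pb(\textrm{no cut time in }[0,t])\leq Ce^{-ct^{1/3}}.
\end{equation}
\end{lem}
\begin{proof}
Add marks of rate $1-r$ on column $0$, and let $d$ be the resulting homogeneous cost. Suppose that $(s,t)\ni0$ is free, and put $i=\lfloor s\rfloor$, $j=\lceil t\rceil$, $k=j-i$. If $k\geq3$, then
\[
d(0,i+1;0,j-1)\leq d(0,s;0,t)\leq D(s,t)\leq D(i,j).
\]
Fix $\lambda\in(2J,1/2)$. The left side is at most $\lambda k$ with probability $\Or(e^{-ck^{2/3}})$, by Proposition~\ref{propTails}. Choose $b_0$ with $\E D(0,b_0)<\lambda b_0$. The right side is bounded by a sum of $\lceil k/b_0\rceil$ independent copies of $D(0,b_0)$, which has exponential moments. So it exceeds $\lambda k$ with probability $\Or(e^{-ck})$. There are at most $k$ pairs $(i,j)$ for each $k$, and summing over $k\geq b$ gives the first bound.

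Fix $b$ with $\Pb(\Lambda_0\geq b)\leq1/2$, and let $t\geq b^2$. Let $E_u$ be the event that column $0$ has no mark in $[u-b,u+b]$ and that no free interval of length in $[b,\sqrt t]$ contains $u$. Deleting marks from column $0$ cannot create a free interval, so $\Pb(E_u)\geq e^{-2rb}/2$. On $E_u$, an interval of length less than $b$ containing $u$ has $D=0$ and is not free. Thus $u$ is a cut time if $E_u$ occurs and $\Lambda_u\leq\sqrt t$. The events $E_u$, $u\in3\sqrt t\,\Z$, are independent, and the second bound follows from the first.
\end{proof}

Let $R_u$ be twice the number of marks on column $0$ in $[u-\Lambda_u,u+\Lambda_u]$. Its law does not depend on $u$, and it has all moments by Lemma~\ref{lemPin}. A geodesic that is at $z\neq0$ at time $u$, inside an excursion, pays at least $2|z|$ and at most $R_u$ for that excursion. Therefore
\begin{equation}\label{eqAdd}
0\leq D(s,u)+D(u,t)-D(s,t)\leq R_u\qquad\textrm{for all }s\leq u\leq t.
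\end{equation}
Since there are arbitrarily large cut times, we can define
\begin{equation}
Y(s)=2Js+\lim_{t\to\infty}\big(D(s,t)-D(0,t)\big),\qquad s\in\R.
\end{equation}
This process has stationary increments, $Y(0)=0$, and by \eqref{eqAdd}
\begin{equation}\label{eqYD}
|Y(s)-Y(t)-D(s,t)+2J(t-s)|\leq R_t\qquad\textrm{for all }s\leq t.
\end{equation}

\begin{prop}\label{propY}
The limit $\sigma^2$ in \eqref{eqConst} exists and belongs to $(0,\infty)$. For $p\geq2$ and $t\geq1$,
\begin{equation}\label{eqMom}
\|D(0,t)-2Jt\|_p\leq C_p\sqrt t,\qquad\Big\|\sup_{|s|\leq t}|Y(s)|\Big\|_p\leq C_p\sqrt t.
\end{equation}
As $K\to\infty$, the process $K^{-1/2}Y(K\,\cdot)$ converges in law to $2\sigma\sqrt{vJ}\,B$, uniformly on compact sets.
\end{prop}
\begin{proof}
By \eqref{eqAdd}, $\E D(0,t)$ is subadditive and $\E D(0,t)-\E R_0$ is superadditive. Hence
\begin{equation}\label{eqMean}
2Jt\leq\E D(0,t)\leq2Jt+\E R_0.
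\end{equation}
Write $\bar D=D-\E D$. Divide $[0,kb]$ into $k$ blocks of length $b$ by repeatedly halving groups of blocks, as evenly as possible. The $j$th round produces at most $2^j$ defects of the form \eqref{eqAdd}. They are independent, since they depend on disjoint time intervals. By the Marcinkiewicz-Zygmund inequality their centered sum has $L^p$ norm at most $C_p2^{j/2}$. Summing over $j\leq\lceil\log_2k\rceil$,
\begin{equation}\label{eqBlocks}
\Big\|\bar D(0,kb)-\sum_{i=1}^k\bar D((i-1)b,ib)\Big\|_p\leq C_p\sqrt k,\qquad\textrm{uniformly in }b.
\end{equation}
Taking $b\in[1,2]$ gives the first bound in \eqref{eqMom}.

For fixed $b$, \eqref{eqAdd} and \eqref{eqBlocks} show that $t^{-1/2}\bar D(0,t)$ is within $Cb^{-1/2}+o(1)$ in $L^2$ of a normalized sum of i.i.d.\ variables. Letting $t\to\infty$ and then $b\to\infty$, we find that $\Var(D(0,t))/t$ has a finite limit, which is $4\sigma^2vJ$, and that $t^{-1/2}\bar D(0,t)$ is asymptotically Gaussian with this variance.

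To prove $\sigma>0$, fix $b$ with $2Jb\geq2\E R_0+1$. Let $F_i$ be the event that column $0$ has no mark in the $i$th block. On $F_i$ we have $D(0,kb)\leq D(0,(i-1)b)+D(ib,kb)$, and the right side is independent of $F_i$. By \eqref{eqMean} it follows that $\Cov(D(0,kb),\mathbf 1_{F_i})\leq-\Pb(F_i)=-e^{-rb}$. The $F_i$ are independent, so Bessel's inequality gives $\Var(D(0,kb))\geq ke^{-rb}$.

By \eqref{eqYD}, the increments of $Y$ over disjoint intervals equal independent copies of $-\bar D$, up to errors bounded in $L^p$. This gives the finite-dimensional convergence, and also $\|Y(i)-Y(j)\|_p\leq C_p|i-j|^{1/2}$ for integers $i,j$. Kolmogorov's chaining argument yields tightness and the maximal inequality along the integers. Both extend to real times because $Y(s)-2Js$ is monotone.
\end{proof}

\section{A variational formula for the shock}\label{sectRing}

\subsection{Decoupling of the environment}
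Extend the marks of the ring periodically to $\Z$, so that the slow columns are $L\Z$, and call the resulting cost $\dper$. We build four environments on $\Z$. Each keeps the marks of some columns and has new independent marks of rate one on all the others.
\begin{itemize}
\item The columns $1,\ldots,L-1$ are kept. This defines $d$, $\dstr$ and the processes $h^\mu$ of Section~\ref{sectStat}.
\item The columns $-m,\ldots,m$ are kept. This defines $D$ and $Y$ as in Section~\ref{sectBond}.
\item The columns $m<x<x_0$ are kept. This defines a homogeneous cost $d_1$.
\item The columns $x_0<x<L-m$ are kept. This defines a homogeneous cost $d_2$.
\end{itemize}
The last three use disjoint sets of bonds of the ring. Thus $Y$, $d_1$ and $d_2$ are independent.

Let $h$ and $h'$ be the height functions of $\eta$ and $\eta'$ on $\Z\times I$, normalized by $h(0,0)=h'(0,0)=0$. Then $h(x+L,s)=h(x,s)+\Delta$, the same holds for $h'$ with $\Delta-2$, and
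\begin{equation}\label{eqQ}
h'(x,0)=h(x,0)-2\cdot\mathbf 1_{\{Q\leq x\}},\qquad0\leq x\leq L.
\end{equation}
For $0\leq x\leq L$ we introduce the two branches
\begin{equation}\label{eqH}
\begin{aligned}
H_1(x)&=\min_{-t_*\leq s\leq0}\{h(0,s)+\dstr(0,s;x,0)\},\\
H_2(x)&=\min_{-t_*\leq s\leq0}\{h(0,s)+\dstr(L,s;x,0)\}+\Delta.
\end{aligned}
\end{equation}

\begin{lem}\label{lemRing}
W.o.p., for all $s\in[-t_*,0]$,
\begin{equation}\label{eqColumn}
h'(0,s)=h(0,s)=2Js-Y(s)+\Or(m),
\end{equation}
and for all $0\leq x\leq L$,
\begin{equation}\label{eqBranches}
h(x,0)=H_1(x)<H_2(x)\ \textrm{ if }x<Q,\qquad h(x,0)=H_2(x)\leq H_1(x)\ \textrm{ if }x\geq Q.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eqMom}, Markov's inequality and monotonicity in time, w.o.p.
\begin{equation}\label{eqD}
|D(s,t)-2J(t-s)|\leq\ell(1+t-s)^{1/2}\qquad\textrm{for all }s\leq t\textrm{ in }I.
\end{equation}
By Lemma~\ref{lemPin}, w.o.p.\ all free intervals in $I$ have length at most $\ell$, there is a cut time $s_*\in[-2t_*,-t_*]$, and $R_0\leq m$. We work on these events and on that of Lemma~\ref{lemShape}. Each excursion of a geodesic for $D$ then costs $\Or(\ell^{3/2})$. So such a geodesic stays in $[-m,m]$, and
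\begin{equation}\label{eqPerD}
\dper(0,s;0,t)\leq D(s,t)\qquad\textrm{for all }s\leq t\textrm{ in }I.
\end{equation}

Let $\gamma$ be an $h$-geodesic started at time $-3t_*$. A part of $\gamma$ that avoids the slow columns, except possibly at its ends, is a translate of a strip path, so \eqref{eqLow} applies to it. We draw three conclusions, which are equally valid for $h'$.

\medskip\noindent(1) \emph{$\gamma$ touches a slow column in every time interval of length $t_*$.} Otherwise this part costs at least $t_*/2-o(L)$, by \eqref{eqLow} with $\mu=0$. A detour along a slow column costs at most $2L+2Jt_*+o(L)$, by \eqref{eqD} and \eqref{eqPerD}. This is smaller, since $t_*/2-2Jt_*=v^2t_*/2\geq5L/2$.

\medskip\noindent(2) \emph{$\gamma$ touches only one slow column.} A passage from $(kL,s)$ to $((k\pm1)L,t)$ through the strip between them costs at least $2J(t-s)+vL-o(L)$, by \eqref{eqLow} with $\mu=\pm v$. As a part of an $h$-geodesic, it costs
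\[
\pm\Delta+h(0,t)-h(0,s)\leq|\Delta|+D(s,t)\leq2J(t-s)+(v-\e)L+o(L),
\]
a contradiction.

\medskip\noindent(3) \emph{The excursions of $\gamma$ from that column stay within distance $m$ of it.} An excursion of duration $u$ costs at least $u/2-\ell(1+u)^{1/3}$ and at most $2Ju+\ell(1+u)^{1/2}$. So its duration and its cost are $\Or(\ell^2)$.

\medskip
Now let $\gamma$ end at $(0,s)$ with $s\in[-t_*,0]$. By (1)--(3), it touches column $0$ at a time $s_0\leq-2t_*$ and stays in $[-m,m]$ afterwards. By \eqref{eqPerD}, this last part is a geodesic for $D(s_0,s)$. It therefore passes through $(0,s_*)$, and $h(0,s)=h(0,s_*)+D(s_*,s)$. With our normalization this reads $h(0,s)=D(s_*,s)-D(s_*,0)$, and the same formula holds for $h'$. The geodesic to $(0,0)$ is within distance $m$ of column $0$ at time $s$, so $|h(0,s)+D(s,0)|\leq2m$. Together with \eqref{eqYD}, this proves \eqref{eqColumn}.

For $0\leq x\leq L$, decompose an $h$-geodesic to $(x,0)$ at its last visit to a slow column. By (1) this visit occurs during $[-t_*,0]$. Hence $h(x,0)=\min\{H_1(x),H_2(x)\}$. In the same way, \eqref{eqColumn} gives $h'(x,0)=\min\{H_1(x),H_2(x)-2\}$. Comparing with \eqref{eqQ} we obtain \eqref{eqBranches}.
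\end{proof}

\subsection{From heights to the shock position}
\begin{lem}\label{lemSlope}
W.o.p., for all $z\in[\e L,(1-\e)L]$ and all $x\leq x'$ within $L^{3/4}$ of $z$:\\
(a) $H_1(x)=vx+\Or(\ell L^{1/2})$, and every minimizer in \eqref{eqH} satisfies $|x+vs|\leq\ell L^{3/4}$;\\
(b) $h^{v-\kappa}(x',0)-h^{v-\kappa}(x,0)\leq H_1(x')-H_1(x)\leq h^{v+\kappa}(x',0)-h^{v+\kappa}(x,0)$, and so
\begin{equation}\label{eqSlope}
|H_1(x')-H_1(x)-v(x'-x)|\leq\kappa(x'-x)+\ell(1+x'-x)^{1/2}.
\end{equation}
The same holds for $x\mapsto H_2(L-x)-\Delta$, with stationary processes in the reflected environment.
\end{lem}
\begin{proof}
By \eqref{eqColumn} and \eqref{eqMom}, w.o.p.\ $h(0,s)=2Js+\Or(\ell L^{1/2})$ on $[-t_*,0]$. Then \eqref{eqLow} with $\mu=v$ gives
\[
h(0,s)+\dstr(0,s;x,0)\geq vx+c(x+vs)^2/L-C\ell L^{1/2}.
\]
For $s=-x/v$, a geodesic from $(m+1,s)$ to $(x,0)$ is a strip path by Lemma~\ref{lemConf}. Hence $\dstr(0,s;x,0)\leq d(0,s;x,0)+2m+2$, and by \eqref{eqUp} the left side above is at most $vx+C\ell L^{1/2}$. This proves (a).

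By (a), both $H_1(x)$ and $H_1(x')$ are minima over the times $s=-u$ covered by Lemma~\ref{lemComp}. The bounds in \eqref{eqComp} do not depend on $u$, so they pass to the minima. Finally \eqref{eqSlope} follows from \eqref{eqRW}.
\end{proof}

Set $x_1=x_0$, $x_2=L-x_0$ and $u_i=x_i/v$. Define
\begin{equation}
\begin{aligned}
Z_1(s,t)&=2J(t-s)+vx_1-d_1(0,s;x_0,t),\\
Z_2(s,t)&=2J(t-s)+vx_2-d_2(L,s;x_0,t),
\end{aligned}
\end{equation}
and
\begin{equation}\label{eqM}
M_i(t)=\sup_{|s-(t-u_i)|\leq L^{4/5}}\{Y(s)+Z_i(s,t)\}.
\end{equation}

\begin{prop}\label{propRed}
For each $t\in\R$, w.o.p.,
\begin{equation}\label{eqRed}
Q(t)-x_0=\frac{M_1(t)-M_2(t)}{2v}+\Or(L^{0.32}),
\end{equation}
with constants independent of $t$.
\end{prop}
\begin{proof}
A shift of time by $t$ replaces $Y$ by $Y(t+\cdot)-Y(t)$, and the constant $Y(t)$ cancels in \eqref{eqRed}. So we may take $t=0$.

Let $|s+u_1|\leq L^{4/5}$. Apply Lemma~\ref{lemConf} to both $d$ and $d_1$. In either environment the geodesics from $(2m+1,s)$ to $(x_0-m-1,0)$ only use the columns $m<x<x_0$, where the marks agree. Thus $d$, $d_1$ and $\dstr$ coincide for this pair of points. By the Lipschitz property, $\dstr(0,s;x_0,0)=d_1(0,s;x_0,0)+\Or(m)$. Combining this with \eqref{eqColumn} and Lemma~\ref{lemSlope}(a), and arguing symmetrically for $H_2$, we get
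\[
H_1(x_0)=vx_1-M_1(0)+\Or(m),\qquad H_2(x_0)=\Delta+vx_2-M_2(0)+\Or(m).
\]
Since $v(x_1-x_2)=\Delta+\Or(1)$, the gap $\Gamma=H_2(x_0)-H_1(x_0)$ equals $M_1(0)-M_2(0)+\Or(m)$. By Lemma~\ref{lemSlope}(a) it is also $\Or(L^{0.51})$. For $|x-x_0|\leq L^{0.52}$, \eqref{eqSlope} and its analogue for $H_2$ give
\[
H_1(x)-H_2(x)=2v(x-x_0)-\Gamma+\Or(L^{0.32}).
\]
By \eqref{eqBranches}, the left side is negative exactly when $x<Q$. Hence $Q-x_0=\Gamma/(2v)+\Or(L^{0.32})$.
\end{proof}

\section{Convergence of the shock position}\label{sectConv}

\subsection{Localization of the maximizer}
Let $M_i^K(t)$ be the supremum in \eqref{eqM} restricted to $|s-(t-u_i)|\leq KL^{2/3}$.
\begin{lem}\label{lemLoc}
For every $p\geq2$, uniformly in $t$,
\begin{equation}\label{eqLoc}
\|M_i(t)-Y(t-u_i)\|_p\leq C_pL^{1/3},\qquad\lim_{K\to\infty}\limsup_{L\to\infty}\Pb(M_i(t)\neq M_i^K(t))=0.
\end{equation}
\end{lem}
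\begin{proof}
Take $t=0$ and $x=x_i$. By the symmetries of the homogeneous environment and \eqref{eqg}, the process $u\mapsto Z_i(-u,0)$ has the law of
\begin{equation}\label{eqZlaw}
u\mapsto g(x,u)-d(0,0;x,u)-\frac{v^2(u-u_i)^2}{2u}.
\end{equation}
Let $|b-u_i|\leq2L^{4/5}$, and let $U$ be the first time in $[b,b+L^{2/3}]$ at which $d(0,0;x,u)\leq g(x,u)-\lambda L^{1/3}$, with $U=\infty$ if there is none. It is a stopping time. On $\{U<\infty\}$, Proposition~\ref{propTails} shows that with conditional probability at least $1/2$,
\[
d(x,U;2x,2b)\leq g(x,2b-U)+CL^{1/3}.
\]
Moreover $g(x,U)+g(x,2b-U)\leq g(2x,2b)+CL^{1/3}$ by Taylor expansion. The triangle inequality and Proposition~\ref{propTails} now give
\begin{equation}\label{eqStop}
\Pb(U<\infty)\leq2\,\Pb\big(d(0,0;2x,2b)\leq g(2x,2b)-(\lambda-2C)L^{1/3}\big)\leq C'e^{-c\lambda}.
\end{equation}

Let $W_j$ be the supremum of $Y(-u)-Y(-u_i)+Z_i(-u,0)$ over those $u\in u_i+[j,j+1]L^{2/3}$ with $|u-u_i|\leq L^{4/5}$. On this set the parabola in \eqref{eqZlaw} is at least $(c_0j^2-C)L^{1/3}$, for some $c_0>0$. By \eqref{eqStop} and \eqref{eqMom}, whenever $\lambda+c_0j^2\geq1$,
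\begin{equation}\label{eqW}
\Pb(W_j>\lambda L^{1/3})\leq Ce^{-c(\lambda+c_0j^2)}+C_p\frac{(1+|j|)^{p/2}}{(\lambda+c_0j^2)^p}.
\end{equation}
Since $p$ is arbitrary, the sum over $j$ decays faster than any power of $\lambda$. On the other side, $M_i(0)-Y(-u_i)\geq Z_i(-u_i,0)$, and $L^{-1/3}Z_i(-u_i,0)$ has exponential tails. This proves the first claim.

For the second, take $\lambda=-c_0K^2/2$. The sum of \eqref{eqW} over $|j|\geq K-1$ tends to $0$ as $K\to\infty$, and so does $\Pb(Z_i(-u_i,0)\leq\lambda L^{1/3})$, both uniformly in $L$.
\end{proof}

\subsection{The scaling limit}
The endpoints in $Z_i$ vary in time rather than in space. We pass from one to the other by slow decorrelation, following~\cite{CLW16}.
\begin{lem}\label{lemSheet}
If $\Delta=o(L)$, then $(y,\theta)\mapsto\alpha^{-1}Z_i(-u_i+\beta y,\beta\theta)$ converges in law to an Airy sheet, uniformly on compact sets.
\end{lem}
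\begin{proof}
By reflection it is enough to treat $i=1$. The function
\[
F(z,s;x,t)=2J(t-s)+v(x-z)-d_1(z,s;x,t)
\]
is superadditive under concatenation. For $|y|,|\theta|\leq K$ put $p=(0,-u_1+\beta y)$ and $q=(x_0,\beta\theta)$. Move $p$ and $q$ along lines of velocity $v$, rounding to integer columns. Let $p_{\rm in},q_{\rm in}$ be the points reached at the times $-u_1+(K+1)\beta$ and $-(K+1)\beta$. Let $p_{\rm out},q_{\rm out}$ be those reached at the times $-u_1-(K+1)\beta$ and $(K+1)\beta$.

By \eqref{eqg} and \eqref{eqUp}, applied on a shifted time window, w.o.p.\ $F\geq-C\ell L^{2/9}$ on all of these short segments. As $\ell L^{2/9}=o(\alpha)$, uniformly in $(y,\theta)$,
\[
F(p_{\rm in};q_{\rm in})-o(\alpha)\leq F(p;q)\leq F(p_{\rm out};q_{\rm out})+o(\alpha).
\]
In both bounds the two times are fixed, their difference is $T(1+o(1))$, and the endpoints are displaced in space by $-v\beta y$ and $-v\beta\theta$. By Proposition~\ref{propSheet}, both bounds divided by $\alpha$ converge to $\cS(-y,-\theta)$, which is again an Airy sheet~\cite{DOV22}. In any joint subsequential limit they are ordered and have the same law, so they are equal. The claim follows.
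\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmKPZ}]
We have $(u_1-T)/\beta\to w$ and $(u_2-T)/\beta\to-w$. Since $4\sigma^2vJ\beta/\alpha^2=2\sigma^2$, Proposition~\ref{propY} and Lemma~\ref{lemSheet} give
\begin{multline*}
\alpha^{-1}\big(Y(-T+\beta y)-Y(-T),\ Z_1(-T+\beta y,\beta\theta),\ Z_2(-T+\beta y,\beta\theta)\big)\\
\longrightarrow\big(\sqrt2\sigma B(y),\ \cS_1(y+w,\theta),\ \cS_2(y-w,\theta)\big)
\end{multline*}
in law, uniformly on compact sets. The convergence is joint and the limits are independent, because $Y,d_1,d_2$ are independent. So the suprema over compact sets of $y$ converge jointly, for finitely many values of $\theta$. By Lemma~\ref{lemLoc} we can remove the restriction on $y$. Thus the variables $\alpha^{-1}(M_i(\beta\theta)-Y(-T))$ converge jointly to the maxima in \eqref{eqX}, and by \eqref{eqLoc} and \eqref{eqMom} they are bounded in every $L^p$.

Since $L^{0.32}=o(\alpha)$, Proposition~\ref{propRed} gives the convergence in law. Its exceptional event contributes nothing to the moments, because $|Q(t)-x_0|\leq L$. Hence all joint moments converge as well.

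Let $X'$ be the second maximum in \eqref{eqX} at $\theta=0$. Choosing $y=0$ in the first one gives $X_w(0)\geq\cS_1(w,0)-X'$, with independent terms. The GUE Tracy-Widom upper tail then yields $\Pb(X_w(0)>s)\geq ce^{-Cs^{3/2}}$ for $s\geq1$. So $X_w(0)$ is not Gaussian.

To exclude atoms, condition on $B$ and $\cS_2$. The first maximum is attained in $[-k,k]$ for some integer $k$. So it suffices to show that $\max_{|y|\leq k}\{\phi(y)+\cS_1(y+w,0)\}$ has no atoms for a fixed continuous $\phi$. By the Brownian Gibbs property~\cite{CH14}, the law of $\cS_1(\cdot+w,0)$ on $[-k-1,k+1]$, given its endpoint values, is absolutely continuous with respect to that of a Brownian bridge. Such a bridge is the sum of $\xi\psi$ and an independent process, where $\xi$ is a nondegenerate Gaussian variable and $\psi$ is the trapezoid equal to $1$ on $[-k,k]$. Its maximum therefore has a density.
\end{proof}

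\begin{proof}[Proof of Theorem~\ref{ThmGauss}]
By Proposition~\ref{propRed} and Lemma~\ref{lemLoc}, uniformly in $t$,
\[
\Big\|Q(t)-x_0-\frac{Y(t-u_1)-Y(t-u_2)}{2v}\Big\|_p\leq C_pL^{1/3}=o(|\Delta|^{1/2}).
\]
We have $u_1-u_2=\Delta/v^2+\Or(1)$. The result follows from Proposition~\ref{propY} with $K=|\Delta|/v^2$ and the stationarity of the increments of $Y$, since $4\sigma^2vJK/(2v)^2=\sigma^2J|\Delta|/v^3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorJL}]
The two asymptotic formulas are the convergence of the variance in Theorems~\ref{ThmGauss} and~\ref{ThmKPZ}. The first statement holds because every subsequence has a further subsequence to which one of these theorems applies, and all the limits have positive variance.
\end{proof}

\section{Behavior on the two sides of the shock}\label{sectLocal}
\begin{proof}[Proof of Theorem~\ref{ThmLocal}]
We may assume that $\e$ is as small as in Section~\ref{sectStat}, and we choose $\delta<\e/4$.

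(a) Cut the interval into pieces of length between $L^\e$ and $3L^\e$. On each piece use \eqref{eqBranches} together with \eqref{eqSlope} or its analogue for $H_2$. The slopes $v$ and $-v$ correspond to the densities $\rho_-$ and $\rho_+$.

(b) Let $\zeta_1,\zeta_2$ be the particle configurations with height functions $H_1,H_2$. By Lemma~\ref{lemSlope}(b) with $x'=x+1$, near $z$ the configuration $\zeta_1$ lies w.o.p.\ between two Bernoulli configurations of densities $\rho_-\mp\kappa/2$. Being ordered, these differ at a given site with probability at most $\kappa+o(1)$. Hence the law of $\tau_z\zeta_1$ converges to $\nu_-$, and likewise that of $\tau_z\zeta_2$ converges to $\nu_+$.

The limit laws of $Q$ have no atoms, so $\sup_z\Pb(|Q-z|\leq k)\to0$ for fixed $k$. Thus, by \eqref{eqBranches}, for every continuous function $\varphi$ on $\{0,1\}^\Z$,
\begin{multline}\label{eqMix}
\big|\E\varphi(\tau_z\eta)-\Pb(Q>z)\nu_-(\varphi)-\Pb(Q\leq z)\nu_+(\varphi)\big|\\
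\leq\nu_-(|\varphi-\nu_-(\varphi)|)+\nu_+(|\varphi-\nu_+(\varphi)|)+o(1).
\end{multline}
Take $\varphi=b^{-1}\int_0^bP_sf\,ds$, where $P_s$ is the semigroup of the homogeneous TASEP on $\Z$. Then $\nu_\pm(\varphi)=\nu_\pm(f)$. By stationarity on the ring and finite speed of propagation, $\E\varphi(\tau_z\eta)=\E f(\tau_z\eta)+o(1)$ for fixed $b$. The measures $\nu_\pm$ are extremal invariant~\cite{Li76}. So, by the ergodic theorem, the two terms on the right of \eqref{eqMix} vanish as $b\to\infty$.
\end{proof}

\appendix
\section{Known results for step initial condition}
Here all bonds of $\Z$ have rate one.
\begin{prop}\label{propTails}
For each $a\in(0,1)$ there are $C,c>0$ such that, for all $t\geq1$, $|x|\leq at$ and $\lambda\geq0$,
\begin{equation}
\Pb\big(|d(0,0;x,t)-g(x,t)|\geq\lambda t^{1/3}\big)\leq Ce^{-c\lambda}.
\end{equation}
\end{prop}
For $k>|x|$ of the same parity as $x$, the event $d(0,0;x,t)\geq k$ says that the exponential last passage time to $((k+x)/2,(k-x)/2)$ is at most $t$. This time is distributed as the largest eigenvalue of a Laguerre ensemble~\cite{Jo00}, whose tails are bounded in Theorem~2 of~\cite{LR10}. This covers $\lambda\leq ct^{2/3}$. Larger $\lambda$ follow from monotonicity in $\lambda$ and from $|x|\leq d(0,0;x,t)\leq|x|+2P$, where $P$ is the number of marks on column $x$ in $(0,t]$.

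\begin{prop}\label{propSheet}
Let $|v|<1$ and $J=(1-v^2)/4$. Put $z=\lfloor2J^{1/3}t^{2/3}y\rfloor$ and $x=\lfloor vt+2J^{1/3}t^{2/3}\theta\rfloor$. As $t\to\infty$,
\begin{equation}
(y,\theta)\mapsto\frac{2Jt+v(x-z)-d(z,0;x,t)}{2J^{2/3}t^{1/3}}
\end{equation}
converges in law to the Airy sheet $\cS$, uniformly on compact sets.
\end{prop}
The functions $d(z,0;\cdot,t)$ are the heights of step initial conditions at all positions $z$, driven by the same clocks. So this is the Airy sheet limit of the colored ASEP of Aggarwal, Corwin and Hegde~\cite{ACH24}, in the case $q=0$. See also~\cite{DV21,ACH24b}.

\begin{thebibliography}{99}
\bibitem{ACH24} A.~Aggarwal, I.~Corwin and M.~Hegde, \emph{Scaling limit of the colored ASEP and stochastic six-vertex models}, arXiv:2403.01341.
\bibitem{ACH24b} A.~Aggarwal, I.~Corwin and M.~Hegde, \emph{KPZ fixed point convergence of the ASEP and stochastic six-vertex models}, arXiv:2412.18117.
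\bibitem{ACS26} A.~Aggarwal, I.~Corwin and D.~Schmid, \emph{Periodic directed landscape}, arXiv:2607.18104.
\bibitem{BSaS17} R.~Basu, S.~Sarkar and A.~Sly, \emph{Invariant measures for TASEP with a slow bond}, arXiv:1704.07799.
\bibitem{BSS14} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Last passage percolation with a defect line and the solution of the slow bond problem}, arXiv:1408.3464.
\bibitem{BuF22} A.~Bufetov and P.L.~Ferrari, \emph{Shock fluctuations in TASEP under a variety of time scalings}, Ann. Appl. Probab. \textbf{32} (2022).
\bibitem{BF22} O.~Busani and P.L.~Ferrari, \emph{Universality of the geodesic tree in last passage percolation}, Ann. Probab. \textbf{50} (2022).
\bibitem{CP15} E.~Cator and L.~Pimentel, \emph{On the local fluctuations of last-passage percolation models}, Stoch. Proc. Appl. \textbf{125} (2015).
\bibitem{CFS18} S.~Chhita, P.L.~Ferrari and H.~Spohn, \emph{Limit distributions for KPZ growth models with spatially homogeneous random initial conditions}, Ann. Appl. Probab. \textbf{28} (2018).
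\bibitem{CH14} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014).
\bibitem{CLW16} I.~Corwin, Z.~Liu and D.~Wang, \emph{Fluctuations of TASEP and LPP with general initial data}, Ann. Appl. Probab. \textbf{26} (2016).
\bibitem{CLST13} O.~Costin, J.L.~Lebowitz, E.R.~Speer and A.~Troiani, \emph{The blockage problem}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{8} (2013).
\bibitem{DOV22} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022).
\bibitem{DV21} D.~Dauvergne and B.~Vir\'ag, \emph{The scaling limit of the longest increasing subsequence}, arXiv:2104.08210.
\bibitem{FF94} P.A.~Ferrari and L.R.G.~Fontes, \emph{Shock fluctuations in the asymmetric simple exclusion process}, Probab. Theory Relat. Fields \textbf{99} (1994).
\bibitem{FGN19} P.L.~Ferrari, P.~Ghosal and P.~Nejjar, \emph{Limit law of a second class particle in TASEP with non-random initial condition}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{55} (2019).
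\bibitem{FN15} P.L.~Ferrari and P.~Nejjar, \emph{Anomalous shock fluctuations in TASEP and last passage percolation models}, Probab. Theory Relat. Fields \textbf{161} (2015).
\bibitem{FO19} P.L.~Ferrari and A.~Occelli, \emph{Time-time covariance for last passage percolation with generic initial profile}, Math. Phys. Anal. Geom. \textbf{22} (2019).
\bibitem{JL92} S.A.~Janowsky and J.L.~Lebowitz, \emph{Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process}, Phys. Rev. A \textbf{45} (1992).
\bibitem{JL94} S.A.~Janowsky and J.L.~Lebowitz, \emph{Exact results for the asymmetric simple exclusion process with a blockage}, J. Stat. Phys. \textbf{77} (1994).
\bibitem{Jo00} K.~Johansson, \emph{Shape fluctuations and random matrices}, Comm. Math. Phys. \textbf{209} (2000).
\bibitem{LR10} M.~Ledoux and B.~Rider, \emph{Small deviations for beta ensembles}, Electron. J. Probab. \textbf{15} (2010).
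\bibitem{Li76} T.M.~Liggett, \emph{Coupling the simple exclusion process}, Ann. Probab. \textbf{4} (1976).
\bibitem{Pi18} L.~Pimentel, \emph{Local behaviour of Airy processes}, J. Stat. Phys. \textbf{173} (2018).
\bibitem{SSZ24} S.~Sarkar, A.~Sly and L.~Zhang, \emph{Infinite order phase transition in the slow bond TASEP}, Comm. Pure Appl. Math. \textbf{77} (2024).
\bibitem{Sch93} G.~Sch\"utz, \emph{Generalized Bethe ansatz solution of a one-dimensional asymmetric exclusion process on a ring with blockage}, J. Stat. Phys. \textbf{71} (1993).
\bibitem{Se98} T.~Sepp\"al\"ainen, \emph{Coupling the totally asymmetric simple exclusion process with a moving interface}, Markov Process. Related Fields \textbf{4} (1998).
\bibitem{Se01} T.~Sepp\"al\"ainen, \emph{Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond}, J. Stat. Phys. \textbf{102} (2001).
\end{thebibliography}

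\end{document}
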